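\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\bs}{\backslash}

\title[Proper actions on CAT(0) complexes and Property A]
{Groups Acting Properly on Two-Dimensional CAT(0) Complexes Need Not
Satisfy Property~A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group that acts freely and properly
on a locally finite $2$-dimensional $\CAT(0)$ complex and contains an
expander. The group does not satisfy Property~A and has no coarse
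embedding into Hilbert space. The construction is arithmetic and
involves no random choices.
\end{abstract}

\maketitle

\section{Introduction}

Yu's Property~A \cite{Yu} is a weak form of amenability. A finitely
generated group has it exactly when its reduced $C^*$-algebra is exact
\cite{HR,Ozawa}. It follows from finite asymptotic dimension \cite{HR}
and it guarantees a coarse embedding into Hilbert space \cite{Yu}.
Nonpositive curvature in finite dimensions is one of its main sources.
A finitely generated group satisfies Property~A if it acts metrically
properly on a symmetric space of noncompact type \cite{GHW}, on a
building \cite{Campbell,DS}, on a finite-dimensional $\CAT(0)$ cube
complex \cite{BCGNW} or, by a theorem of Hoda and Osajda \cite{HO}, on
a $2$-dimensional systolic complex, that is, a $\CAT(0)$ complex of
unit equilateral triangles. Blufstein, Chepoi, Gui and Osajda have
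recently extended the last result and strengthened its conclusion to
finite Assouad--Nagata dimension \cite{BCGO1,BCGO2}. None of these
theorems requires the action to be cocompact. This suggests that a
proper action on any finite-dimensional $\CAT(0)$ complex might be
enough.

We show that it is not, already in dimension two.

\begin{mainthm}
There is a finitely generated group $\Gamma$ acting freely and
properly by simplicial isometries on a complete, locally finite,
piecewise Euclidean $\CAT(0)$ simplicial complex $X$ of dimension $2$,
such that
\begin{enumerate}
\item the orbit maps $\Gamma\to X$ are quasi-isometric embeddings, and
\item the graphs of an expander embed quasi-isometrically in $\Gamma$,
with uniform constants.
\end{enumerate}
In particular, $\Gamma$ does not coarsely embed into Hilbert space,
does not satisfy Property~A and has infinite asymptotic dimension.
\end{mainthm}

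The dimension is optimal, since finitely generated groups acting
properly on trees are virtually free. The action is not cocompact and
$X$ has infinitely many shapes of triangles, so the theorem does not
decide whether $\CAT(0)$ groups satisfy Property~A. Outside a family
of disjoint finite cones, the triangles of $X$ can be taken as close
to equilateral as we like.

Counterexamples were known for spaces. Gromov \cite{GromovCAT} and
Kondo \cite{Kondo} used cones over graphs of large girth to place
expanders in $\CAT(0)$ spaces. Building on this, Fukaya and Matsuka
obtained proper $2$-dimensional $\CAT(0)$ complexes with no coarse
embedding into Hilbert space; see \cite[Section~1]{BCGO2}. For groups,
the closest result is due to Osajda \cite{Osajda}, who found groups
without Property~A acting properly on $\CAT(0)$ cube complexes. Those
complexes are necessarily infinite-dimensional, and those groups do
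embed coarsely into Hilbert space. To our knowledge, $\Gamma$ is the
first finitely generated group without Property~A known to act
properly on a finite-dimensional $\CAT(0)$ space.

The proof also gives a new way of producing groups without Property~A.
The two known constructions (see \cite{BCGO1}) are those of Gromov
\cite{GromovRW,AD} and Osajda \cite{Osajda}. Both label a sequence of
finite graphs by a probabilistic argument, impose the labels of cycles
as relators, and apply small cancellation theory. We keep Gromov's
idea of using graphs as relators. Our labels come from rational points
of a torus over a function field, and $\CAT(0)$ geometry takes the
place of small cancellation theory. One version of the group is given
by explicit formulas (Remark~\ref{rem:explicit}).

We prove the Main Theorem by attaching cones over an expander $(G_i)$
to one finite graph and folding the cones together where their
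boundaries overlap. For finite classical presentations satisfying a
uniform small cancellation condition, such folding goes back to Gromov
\cite{GromovCAT}; see also Brown \cite{Brown}. Two new difficulties
arise here. The relators are branching graphs, so that overlaps in
different directions must be compatible. We ensure this by placing all
the folds inside one complex of cosets whose links have girth $6$
(Lemma~\ref{lem:link}). Moreover, cones of infinitely many different
sizes must share triangles. We arrange that cones over different
graphs separate long before their apices are reached
(Theorem~\ref{thm:separation}), so that a summable perturbation of the
equilateral metric accommodates all of them (Theorem~\ref{thm:npc}).
The resulting complex has finitely generated fundamental group
(Theorem~\ref{thm:fg}), and the cones are convex in its universal
cover (Theorem~\ref{thm:convex}). This gives the embeddings
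(Theorem~\ref{thm:qi}).

\section{Preliminaries}

We write $G^0$ for the vertex set of a graph $G$. Except in links,
distances in graphs are measured with edges of length one. Our
reference for $\CAT(0)$ geometry is Bridson and Haefliger \cite{BH}.

\subsection{Property A and expanders}\label{sec:A}

A connected graph of bounded degree satisfies \emph{Property~A} if for
every $\varepsilon>0$ there are $R>0$ and probability measures
$\lambda_x$ on its vertices, each supported within distance $R$ of the
vertex $x$, such that $\|\lambda_x-\lambda_y\|_1<\varepsilon$ whenever
$x$ and $y$ are adjacent.

The \emph{expansion} of a finite graph is the largest $h$ such that
every set $U$ of at most half of the vertices is joined to its
complement by at least $h|U|$ edges. An \emph{expander} is a sequence
$(G_i)$ of finite graphs of uniformly bounded degree, with
$|G_i^0|\to\infty$, whose expansions are bounded away from zero. In
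that case $\diam G_i=O(\log|G_i^0|)$. A connected graph of bounded
degree that contains a copy of every $G_i$ as a subgraph has no coarse
embedding into Hilbert space, and hence does not satisfy Property~A
\cite{GromovRW,NY}.

We will need the standard fact that expansion survives the removal of
a few vertices.

\begin{lem}\label{lem:prune}
For all $d,h>0$ there is $\eta>0$ with the following property. Let $G$
be a graph with $n$ vertices, degrees at most $d$ and expansion at
least $h$. If $Q\subseteq G^0$ and $|Q|\le\eta n$, then $G$ has an
induced subgraph that avoids $Q$, has at least $3n/4$ vertices and has
expansion at least $h/2$.
\end{lem}

\begin{proof}
Write $e(\cdot,\cdot)$ for the number of edges between two sets. Let
$S\subseteq G^0\setminus Q$ be a largest set, possibly empty, with
$|S|\le n/2$ and $e(S,W)\le h|S|/2$, where
$W=G^0\setminus(Q\cup S)$. Then $h|S|\le h|S|/2+d|Q|$, so
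$|S|\le 2d\eta n/h$. For small $\eta$ we therefore have
$|Q|+|S|\le\min\{n/4,\,hn/(8d)\}$.

Let $U\subseteq W$ be nonempty with $|U|\le|W|/2$. If $|U|\le n/4$,
then the maximality of $S$ gives
\[
\tfrac h2|U\cup S|<e(U\cup S,W\setminus U)
\le e(U,W\setminus U)+\tfrac h2|S|.
\]
If $|U|>n/4$, then
$e(U,W\setminus U)\ge h|U|-d(|Q|+|S|)\ge h|U|/2$. So $W$ induces the
required subgraph.
\end{proof}

\subsection{Triangle complexes}

A \emph{triangle complex} is a connected, locally finite simplicial
complex of dimension at most $2$ whose simplices carry compatible
Euclidean metrics. We give it the induced length metric. The
\emph{link} of a vertex $y$ is the metric graph with a vertex for each
neighbour of $y$ and an edge for each triangle containing $y$. The
length of this edge is the angle of the triangle at $y$.

\begin{lem}\label{lem:cat}
Let $Z$ be a complete triangle complex in whose links every embedded
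cycle has length at least $2\pi$, and let $X$ be its universal cover.
\begin{enumerate}
\item $X$ is a proper $\CAT(0)$ space.
\item Let $C$ be a finite simply connected triangle complex. Let
$\varphi\colon C\to Z$ be a simplicial map that is isometric on
simplices and injective on links. Suppose that, for each vertex $y$ of
$C$, every embedded arc in the link of $\varphi(y)$ that meets the
image of the link of $y$ exactly in its two endpoints has length at
least $\pi$. Then each lift $C\to X$ of $\varphi$ is an isometric
embedding.
\end{enumerate}
\end{lem}

Part (1) is the link condition together with the Cartan--Hadamard and
Hopf--Rinow theorems \cite[II.5.2, II.5.6, II.4.1 and I.3.7]{BH}. In
part (2), the maps of links preserve distances truncated at $\pi$, so
$\varphi$ is a local isometric embedding and \cite[II.4.14]{BH}
applies.

\subsection{Lattices and quaternions}

Let $q$ be an odd prime and let $K=\F_q((t^{-1}))$. The absolute value
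of $K$ satisfies $|f|=q^{\deg f}$ for $f\in\F_q[t]$, and its valuation
ring is $\fo=\F_q[[t^{-1}]]$. A \emph{lattice} is an $\fo$-module
$L=u\fo^2\subseteq K^2$ with $u\in\GL_2(K)$. Its \emph{level} is
\[
n(L)=-\log_q|\det u|.
\]
A sublattice of index $q$ in $L$ has level $n(L)+1$, and $t^{-1}L$ has
level $n(L)+2$. The homothety classes $[L]$ are the vertices of the
$(q+1)$-regular Bruhat--Tits tree $T$. The neighbours of $[L]$ are the
classes of the lattices strictly between $L$ and $t^{-1}L$
\cite[Chapter~II]{Serre}. By the elementary divisor theorem,
$L'\subseteq L$ if and only if $n(L')-n(L)\ge d_T([L],[L'])$, and the
two sides of this inequality always have the same parity.

Let $M(L)$ be the additive group of $2\times2$ matrices with both
columns in $L$. For $u\in\GL_2(K)$ and $x\in T^0$ put
\[
z_u(x)=n(u\fo^2)-d_T(x,[u\fo^2]).
\]
Then $z_u(x)$ is the level of a lattice in the class $x$, and
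\begin{equation}\label{eq:z}
u\in M(L)\iff n(L)\le z_u([L]).
\end{equation}
For $\gamma\in\SL_2(K)$ we have $z_{\gamma u}(\gamma x)=z_u(x)$.

Choose a nonsquare $\nu\in\F_q$ and a square root $\tau\in K$ of
$t(t-1)$, and set
\[
\mathbf i=\begin{pmatrix}0&\nu\\1&0\end{pmatrix},\qquad
\mathbf j=\begin{pmatrix}\tau&0\\0&-\tau\end{pmatrix}.
\]
The matrices $1,\mathbf i,\mathbf j,\mathbf{ij}$ form a basis of
$M_2(K)$. Their $\F_q[t]$-span $\cO$ is a subring, and
$M_2(K)/\cO$ is compact.

\begin{lem}\label{lem:liouville}
Let $f\in\F_q[t]$ and $u\in f^{-1}\cO$ be nonzero. Then $u$ is
invertible. If $u\in M(L)$, then $n(L)\le2\deg f$.
\end{lem}

\begin{proof}
Write $fu=a+b\mathbf i+c\mathbf j+d\mathbf{ij}$ with polynomial
coefficients. Then
\[
\det(fu)=(a^2-\nu b^2)-t(t-1)(c^2-\nu d^2).
\]
Unless $a=b=0$, the polynomial $a^2-\nu b^2$ is nonzero and vanishes
to even order at $t=0$. The same holds for $c$ and $d$. So $\det(fu)$
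is a nonzero polynomial and $|\det u|\ge q^{-2\deg f}$. Now apply
\eqref{eq:z}.
\end{proof}

For a nonconstant polynomial $f$, consider the congruence subgroup
\[
\Lambda(f)=\{\gamma\in1+f\cO:\det\gamma=1\}\le\SL_2(K).
\]

\begin{lem}\label{lem:girth}
Every nontrivial element of $\Lambda(f)$ moves every point of $T$ by
at least $4\deg f$. In particular, $\Lambda(f)\bs T$ has girth at
least $4\deg f$.
\end{lem}

\begin{proof}
If $\gamma\ne1$, then $2-\tr\gamma=\det(\gamma-1)$ is a nonzero
polynomial divisible by $f^2$. So $|\tr\gamma|\ge q^{2\deg f}>1$.
Hence $\gamma$ is hyperbolic with translation length
$2\log_q|\tr\gamma|\ge4\deg f$.
\end{proof}

The graphs $\Lambda(f)\bs T$ are function field analogues, of the kind
studied by Morgenstern \cite{Morgenstern}, of the Ramanujan graphs of
Lubotzky, Phillips and Sarnak \cite{LPS}. The following is the one
deep result that we use.

\begin{thm}[Drinfeld \cite{Drinfeld}, Jacquet--Langlands \cite{JL}]
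\label{thm:drinfeld}
Let $f$ be nonconstant and coprime to $t(t-1)$. Then
$\Lambda(f)\bs T$ is finite, and its adjacency eigenvalues other than
$\pm(q+1)$ have absolute value at most $2\sqrt q$. In particular, its
expansion is at least $h_q=(q+1-2\sqrt q)/2$.
\end{thm}

We recall how this form is obtained. The ring $\cO$ is an order in a
quaternion division algebra $D$ over $\F_q(t)$ that splits at
infinity. The graph $\Lambda(f)\bs T$ is a component of the finite
adelic quotient of $D^\times$ of level $f$, and its adjacency operator
is the Hecke operator at infinity. One-dimensional automorphic
representations give the eigenvalues $\pm(q+1)$. The others correspond
by \cite{JL} to cuspidal representations of $\GL_2$, which satisfy the
Ramanujan bound by \cite{Drinfeld}.

\section{The complex of cosets and its sheets}

Fix an integer $m\ge24$ and a prime $q\ge m+3$, for instance $m=24$
and $q=29$. For $0\le s\le m$ let $p_s=t-s-2\in\F_q[t]$. These
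polynomials are pairwise coprime and coprime to $t(t-1)$.

\subsection{The complex of cosets}

Let $V=M_2(K)^{m+1}$, with coordinates indexed by $0,\dots,m$, and let
$V(L)=M(L)^{m+1}$. The \emph{complex of cosets} $Y$ is the
$2$-dimensional simplicial complex whose vertices are the cosets
$v+V(L)$, for $v\in V$ and $L$ a lattice, and whose triangles are
\[
\Delta(v;L,L')=\{\,v+V(L),\ v+V(L'),\ v+V(t^{-1}L)\,\},
\qquad L\supsetneq L'\supsetneq t^{-1}L.
\]
The \emph{level} of the vertex $v+V(L)$ is $n(L)$. Adjacent vertices
are nested cosets, and the vertices of a triangle have three
consecutive levels. An edge is \emph{radial} if the levels of its
endpoints differ by two. A vertex $v+V(L)$ has exactly one radial
neighbour of smaller level, namely $v+V(tL)$.

\begin{lem}\label{lem:link}
Let $y$ be a vertex of $Y$ of level $n$ and let
$\pi/3\le\theta<\pi/2$. In the link of $y$, give length $\pi-2\theta$
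to the edges joining levels $n-1$ and $n+1$, and length $\theta$ to
all other edges. Then every embedded cycle has length at least $2\pi$.
\end{lem}

\begin{proof}
Let $y=v+V(L)$ and let $L_0,\dots,L_q$ be the lattices strictly
between $L$ and $t^{-1}L$. The neighbours of $y$ are
\begin{itemize}
\item the coset $v+V(tL)$, of level $n-2$;
\item the cosets $v+V(tL_k)$, of level $n-1$;
\item the cosets of the groups $V(L_k)$ contained in $y$, of level
$n+1$;
\item the cosets of $V(t^{-1}L)$ contained in $y$, of level $n+2$.
\end{itemize}
Call the neighbours of levels $n\pm2$ \emph{poles}, and call the edges
joining levels $n-1$ and $n+1$ \emph{middle edges}. The middle edges
form $q+1$ disjoint stars: the $k$th joins $v+V(tL_k)$ to the cosets
of $V(L_k)$. Every other edge of the link joins a pole to a star, and
each pole is joined to each star by exactly one edge. So an embedded
cycle passes through at least two poles and has at least four edges of
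length $\theta$.

The middle edges are the only edges between levels below $n$ and
levels above $n$, so the cycle has an even number of them. If this
number is positive, then the length of the cycle is at least
$4\theta+2(\pi-2\theta)=2\pi$.

Otherwise the cycle lies in levels $n+1$ and $n+2$, because levels
$n-2$ and $n-1$ span a tree. For $k\ne l$ we have
$V(L_k)\cap V(L_l)=V(t^{-1}L)$, so two vertices of level $n+1$ have at
most one common neighbour of level $n+2$. Hence the cycle has at least
six edges, and its length is at least $6\theta\ge2\pi$.
\end{proof}

For $\theta=\pi/3$ the lemma says that the links of $Y$ have girth at
least $6$, which is the local condition defining $2$-dimensional
systolic complexes.

Let $Y^+$ be the subcomplex spanned by the vertices of level at least
$1$. Its \emph{rim} is the graph spanned by the vertices of levels $1$
and $2$. The group
\[
\Pi=\cO^{m+1}\rtimes\Lambda(p_0)
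\]
acts on $V$ by the maps $v\mapsto\gamma v+a$, where $\gamma$
multiplies each coordinate on the left. Since
$\gamma V(L)=V(\gamma L)$, it acts on $Y$ and preserves levels.

\begin{lem}\label{lem:action}
The following hold.
\begin{enumerate}
\item Every nontrivial element of $\Pi$ moves every vertex of $Y^+$ by
at least $3$ in the $1$-skeleton of $Y^+$.
\item There are finitely many $\Pi$-orbits of vertices of each level.
\item The rim is connected.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The assignment $v+V(L)\mapsto[L]$ is a simplicial map $Y\to T$, so
Lemma~\ref{lem:girth} deals with the elements having $\gamma\ne1$.
Consider a translation by a nonzero $a\in\cO^{m+1}$. By
Lemma~\ref{lem:liouville} with $f=1$, we have $a\notin V(L)$ whenever
$n(L)\ge1$. So $y$ and $y+a$ are disjoint cosets of the same level,
and no vertex of $Y^+$ contains both. They are therefore not adjacent
and have no common neighbour in $Y^+$.

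(2) The graph $\Lambda(p_0)\bs T$ is finite, the group $V/\cO^{m+1}$
is compact and each $V(L)$ is open.

(3) For $v\in V$, the cosets $v+V(L)$ of levels $1$ and $2$ span a
copy of $T$, and these copies cover the rim. The copies for $v$ and
$v+u$ meet if $u\in V(L)$ for some $L$ of level $1$. Every vector of
$K^2$ lies in a lattice of level $1$, so this holds whenever $u$ has
only one nonzero column. Such elements generate $V$.
\end{proof}

By (1), the quotient $\Pi\bs Y^+$ is a simplicial complex with the
same links as $Y^+$. By (2) and (3), the image of the rim is a finite
connected graph. We denote it by $B$.

\subsection{The relator graphs}

Let $\eta$ be given by Lemma~\ref{lem:prune} for $d=q+1$ and $h=h_q$,
and fix an integer $\mu\ge1$ with $q^{-\mu}\le\eta$. For $i\ge1$ set
\begin{gather*}
r_i=3i+\mu+1,\qquad e_i=2^ir_1,\qquad N_i=2e_i+1,\\
f_i=p_0^{\,i}\,(p_1\cdots p_m)^{e_i},\qquad
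v_i=(p_0^{-i},\,p_1^{-e_i},\dots,p_m^{-e_i})\in V,
\end{gather*}
where scalars stand for scalar matrices. Note that $i<r_i\le e_i$.
For $\gamma\in\Lambda(p_0)$ we have $\gamma v_i-v_i\in\cO^{m+1}$
exactly when $\gamma\in\Lambda(f_i)$. So the stabilizer $\Pi_i$ of
$v_i$ in $\Pi$ projects isomorphically onto $\Lambda(f_i)$.

The last $m$ coordinates of $v_i$ make the girth of
$\Lambda(f_i)\bs T$ exceed $4me_i$, although each has a denominator of
degree only $e_i$. The coordinate $p_0^{-i}$ has a much smaller
denominator. It will distinguish the indices $i$ from each other, once
we remove the places where it fails to do so.

For $1\le i<j$ let $U_{ij}=p_0^{-j}+p_0^{-i}\cO$. This set consists of
nonzero elements of $p_0^{-j}\cO$ and is invariant under left
multiplication by $\Lambda(f_j)$. Call $x\in T^0$ \emph{$j$-bad} if
\[
z_u(x)\ge r_i\quad\text{for some $i<j$ and some $u\in U_{ij}$.}
\]
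This condition depends only on the image of $x$ in
$\Lambda(f_j)\bs T$.

\begin{lem}\label{lem:bad}
The proportion of $j$-bad vertices in $\Lambda(f_j)\bs T$ is at most
$\eta$.
\end{lem}

\begin{proof}
Fix $i<j$. For $u\in U_{ij}$ consider the sets of vertices
\[
E_u=\{x:z_u(x)\ge2i+1\},\qquad E'_u=\{x:z_u(x)\ge r_i\}.
\]
If $E'_u$ is nonempty, then these are concentric balls in $T$ whose
radii differ by $i+\mu$. Increasing the radius of a ball by one
multiplies its cardinality by at least $q$, so
$|E'_u|\le q^{-i-\mu}|E_u|$.

The sets $E_u$ are pairwise disjoint. Indeed, let
$x\in E_u\cap E_{u'}$ and let $L$ be the lattice in the class $x$ of
level $\min\{z_u(x),z_{u'}(x)\}$. Then
$u-u'\in M(L)\cap p_0^{-i}\cO$ by \eqref{eq:z}. As $n(L)>2i$,
Lemma~\ref{lem:liouville} gives $u=u'$.

The group $\Lambda(f_j)$ acts freely on $U_{ij}$, and
$\gamma E_u=E_{\gamma u}$. So, as $u$ ranges over orbit
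representatives, the sets $E_u$ inject into $\Lambda(f_j)\bs T$ with
disjoint images. The images of the sets $E'_u$ therefore cover a
proportion at most $q^{-i-\mu}$ of the vertices. Finally,
$\sum_{i\ge1}q^{-i-\mu}\le q^{-\mu}\le\eta$.
\end{proof}

For each $i\ge1$, choose a connected subgraph
\[
G_i\subseteq\Lambda(f_i)\bs T
\]
with at least one edge and no $i$-bad vertex. By
Theorem~\ref{thm:drinfeld}, Lemma~\ref{lem:bad} and
Lemma~\ref{lem:prune}, \emph{the $G_i$ can be chosen to form an
expander}, with $G_i$ containing at least three quarters of the
vertices of $\Lambda(f_i)\bs T$. We will not use such a choice before
Theorem~\ref{thm:qi}.

\subsection{Sheets}

Let $T_i\subseteq T$ be the preimage of $G_i$. Let $S_i\subseteq Y^+$
be the union of the triangles $\Delta(v_i;L,L')$ such that $[L]$ and
$[L']$ span an edge of $T_i$ and $1\le n(L)\le N_i-1$. This subcomplex
is $\Pi_i$-invariant. Its $\Pi$-translates are the \emph{sheets of
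type $i$}.

The lattices representing the two ends of an edge of $T$ form a chain
with one lattice of each level. So the part of $S_i$ over an edge of
$T_i$ is a \emph{strip} of triangles with one vertex of each level
$1,\dots,N_i+1$, as in Figure~\ref{fig:strip}. Strips over adjacent
edges are glued along a radial path, and $S_i$ is homeomorphic to
$T_i\times[0,1]$. Levels $1$ and $2$ span the \emph{outer boundary} of
the sheet, and levels $N_i$ and $N_i+1$ span its \emph{inner
boundary}. Both are copies of $T_i$.

\begin{figure}
\centering
\begin{tikzpicture}[scale=0.95]
\coordinate (y1) at (0,1.1);  \coordinate (y2) at (1,-1);
\coordinate (y3) at (2,0.9);  \coordinate (y4) at (3,-0.8);
\coordinate (y5) at (4,0.7);  \coordinate (y6) at (5,-0.6);
\coordinate (o) at (11,0);
\fill[black!10] (y5)--(y6)--(o)--cycle;
\draw (y1)--(o)--(y2);
\draw (y2)--(y3)--(y4)--(y5);
\draw[very thick] (y1)--(y2) (y5)--(y6);
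\foreach \p in {y1,y2,y3,y4,y5,y6,o} \fill (\p) circle (2pt);
\node[above] at (y1) {$1$};   \node[below] at (y2) {$2$};
\node[above] at (y3) {$3$};   \node[below] at (y4) {$\cdots$};
\node[above] at (y5) {$N_i$}; \node[below] at (y6) {$N_i+1$};
\node[above] at (o) {apex};
\end{tikzpicture}
\caption{A strip in a sheet of type $i$, with its vertices marked by
their levels. The thick edges lie in the outer and inner boundaries.
The shaded triangle is added in Section~\ref{sec:cap}.}
\label{fig:strip}
\end{figure}

\begin{thm}\label{thm:separation}
The following hold.
\begin{enumerate}
\item If $g\in\Pi\setminus\Pi_i$, then $S_i$ and $gS_i$ share no
vertex of level at least $N_i$.
\item If $i<j$, then a sheet of type $i$ and a sheet of type $j$ share
no vertex of level at least $r_i$.
\end{enumerate}
In particular, the inner boundary of a sheet meets no other sheet.
\end{thm}

\begin{proof}
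(1) If $v_i+V(L)$ is a shared vertex, then $gv_i-v_i\in V(L)$. Some
coordinate of $gv_i-v_i$ is nonzero, and it lies in $f^{-1}\cO$ for a
polynomial $f$ of degree at most $e_i$. So $n(L)\le2e_i<N_i$ by
Lemma~\ref{lem:liouville}.

(2) After translating, we may take the sheets to be $gS_i$ and $S_j$.
If $v_j+V(L)$ is a shared vertex, then $v_j-gv_i\in V(L)$. The zeroth
coordinate $u$ of $v_j-gv_i$ belongs to $U_{ij}$. The vertex $[L]$ of
$T_j$ is not $j$-bad, so $n(L)\le z_u([L])<r_i$ by \eqref{eq:z}.

The last assertion follows because $r_k\le r_i<N_i$ for $k\le i$.
\end{proof}

\section{The capping of sheets}\label{sec:cap}

Let $Z^\circ\subseteq\Pi\bs Y^+$ be the union of $B$ and the images of
all the sheets. By Theorem~\ref{thm:separation}, the inner boundaries
of the $S_i$ project onto disjoint copies of the graphs $G_i$ in
$Z^\circ$. Attach a simplicial cone, the $i$th \emph{cap}, along each
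of these copies. We call the resulting complex $Z$, and set
\[
\Gamma=\pi_1(Z),\qquad X=\text{the universal cover of $Z$}.
\]
Let $C_i$ be the union of $\Pi_i\bs S_i$ and the $i$th cap. This finite
complex is homeomorphic to the cone over its outer boundary $G_i$. It
comes with a simplicial map $\varphi_i\colon C_i\to Z$ that is
injective on links and sends the outer boundary into $B$.

We now define the metric. Put
\[
\delta_i=\frac{\pi}{2me_i}.
\]
For $n\ge1$ let $k(n)$ be the least $k\ge1$ with $n\le r_k$. Define
angles $\theta_i(n)$ for $1\le n\le N_i+1$ by
\[
\theta_i(1)=\frac\pi3,\qquad
\theta_i(n+1)-\theta_i(n)=\delta_{\min\{i,\,k(n)\}}.
\]

\begin{lem}\label{lem:angles}
The following hold.
\begin{enumerate}
\item $\theta_i$ is increasing and concave, and
$\theta_i(N_i+1)-\theta_i(N_i)=\delta_i$.
\item If $i<j$, then $\theta_i(n)=\theta_j(n)$ for $n\le r_i$.
\item $\pi/3\le\theta_i(n)\le\pi/3+2\pi/m\le5\pi/12$.
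\end{enumerate}
\end{lem}

\begin{proof}
The sequence $(\delta_k)$ decreases, $k(n)$ is nondecreasing and
$k(N_i)\ge i$. This gives (1). For $n\le r_i$ we have $k(n)\le i$,
which gives (2). The function $k(n)$ takes each value at most $r_1$
times, so the total increase of $\theta_i$ is at most
\[
\sum_{k\ge1}r_1\delta_k+N_i\delta_i
\le\frac{\pi}{2m}+\frac{3\pi}{2m}=\frac{2\pi}{m}.\qedhere
\]
\end{proof}

Consider a sheet of type $i$ and write $\theta_n=\theta_i(n)$. Give
length
\[
\frac1{\sin\theta_n\sin\theta_{n+1}}\in[1,4/3]
\]
to each edge joining levels $n$ and $n+1$, and length
\[
\frac{\sin(\theta_{n-1}+\theta_{n+1})}
{\sin\theta_{n-1}\sin\theta_n\sin\theta_{n+1}}
\]
to each radial edge joining levels $n-1$ and $n+1$. By the law of
sines, a triangle with vertices of levels $n-1$, $n$, $n+1$ becomes a
Euclidean triangle with respective angles
\begin{equation}\label{eq:sheet}
\theta_{n-1},\qquad \pi-\theta_{n-1}-\theta_{n+1},\qquad\theta_{n+1}.
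\end{equation}
These angles are within $4\pi/m\le\pi/6$ of $\pi/3$, so the triangles
are uniformly bi-Lipschitz to a unit equilateral triangle. Sheets of
different types give the same length to a shared edge, by
Theorem~\ref{thm:separation}(2) and Lemma~\ref{lem:angles}(2). In
particular, the length of an edge joining levels $1$ and $2$ does not
depend on $i$, and we give this length to every edge of the rim. All
lengths are $\Pi$-invariant and so descend to $Z^\circ$.

A triangle of the $i$th cap has a vertex of level $N=N_i$, a vertex of
level $N+1$, and the apex. The length of its base is already
specified. We give it the respective angles
\begin{equation}\label{eq:cap}
\theta_N,\qquad\pi-\theta_{N+1},\qquad\delta_i,
\end{equation}
which sum to $\pi$ by Lemma~\ref{lem:angles}(1).

\begin{thm}\label{thm:npc}
$Z$ is a complete triangle complex in whose links every embedded cycle
has length at least $2\pi$. Hence $X$ is a proper $\CAT(0)$ space, on
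which $\Gamma$ acts freely and properly.
\end{thm}

\begin{proof}
The links of $Y$ are finite, and the caps are finite and disjoint, so
$Z$ is locally finite. It is connected because $B$ and the $C_i$ are.
Assign the level $N_i$ to the $i$th apex and extend the level affinely
over the simplices of $Z$. The resulting function is uniformly
Lipschitz on the simplices of $Z^\circ$, and on a triangle of the
$i$th cap its gradient has norm $\sin\theta_i(N_i+1)\le1$. Its
sublevel sets are compact, by Lemma~\ref{lem:action}(2) and because
$N_i\to\infty$. So closed balls in $Z$ are compact and $Z$ is
complete.

It remains to examine the link of a vertex $y$. There are three cases.

Suppose that $y\in Z^\circ$ has level $n$ and lies in no cap. Lift $y$
to $Y$. Its link in $Z$ is a subgraph of its link in $Y$, and has no
edges unless $y$ lies in a sheet. By Theorem~\ref{thm:separation}(2)
and Lemma~\ref{lem:angles}(2), the number $\theta=\theta_i(n)$ is the
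same for all types $i$ of sheets containing $y$. By \eqref{eq:sheet}
and concavity, an edge of the link joining levels $n-1$ and $n+1$ has
length
\[
\pi-\theta_i(n-1)-\theta_i(n+1)\ge\pi-2\theta,
\]
and every other edge has length $\theta$. So Lemma~\ref{lem:link}
applies.

Suppose that $y$ lies in the base of the $i$th cap, and write $N=N_i$.
By Theorem~\ref{thm:separation}, its link in $Z$ equals its link in
$C_i$. This link consists of arcs with common endpoints and disjoint
interiors, one for each edge of $G_i$ at $y$. By \eqref{eq:sheet} and
\eqref{eq:cap}, each arc has length
\[
\theta_N+(\pi-\theta_{N-1}-\theta_{N+1})+\theta_N\ge\pi
\quad\text{or}\quad
\theta_{N+1}+(\pi-\theta_{N+1})=\pi,
\]
according as $y$ has level $N$ or $N+1$. An embedded cycle consists of
two such arcs.

Finally, suppose that $y$ is the $i$th apex. Its link is $G_i$ with
edges of length $\delta_i$. By Lemma~\ref{lem:girth}, an embedded
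cycle has at least $4\deg f_i>4me_i=2\pi/\delta_i$ edges.

The last assertion follows from Lemma~\ref{lem:cat}(1).
\end{proof}

Each vertex of $Z^\circ$ is joined to $B$ by a unique radial path
along which the level decreases. Sending the vertex to the end of this
path collapses every strip onto its outer edge. This defines a
simplicial retraction
\[
\rho\colon Z^\circ\to B.
\]

\begin{thm}\label{thm:fg}
$\Gamma$ is the quotient of the finitely generated free group
$\pi_1(B)$ by the normal closure of the images of the cycles of the
graphs $G_i$.
\end{thm}

\begin{proof}
Every edge $e$ of $Z^\circ$ outside $B$ lies in the image of a strip.
Across that strip, $e$ is homotopic relative to its endpoints to the
path made of $\rho(e)$ and the radial paths from the endpoints of $e$
to $B$. In an edge loop based in $B$ these radial paths cancel, so the
loop is homotopic to its image under $\rho$. As $\rho$ is a
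retraction, $\pi_1(B)\to\pi_1(Z^\circ)$ is an isomorphism. The base of
the $i$th cap is connected, and $\rho$ maps it to $B$ in the same way
as $\varphi_i$ maps the outer boundary $G_i$. Now apply van Kampen's
theorem.
\end{proof}

\begin{thm}\label{thm:convex}
Each lift $C_i\to X$ of $\varphi_i$ is an isometric embedding.
\end{thm}

\begin{proof}
We check the hypothesis of Lemma~\ref{lem:cat}(2). At the vertices of
the cap, $\varphi_i$ is an isomorphism on links and there is nothing
to prove. Any other vertex of $C_i$ is represented by a vertex
$y=v_i+V(L)$ of $S_i$ of level $n\le N_i-1$.

Equip the link of $y$ in $Y$ with the metric of Lemma~\ref{lem:link}
for $\theta=\theta_i(n)$. Each edge of $T_i$ at $[L]$ corresponds to a
lattice $L'$ strictly between $L$ and $t^{-1}L$, and gives the path
\[
v_i+V(tL),\quad v_i+V(tL'),\quad v_i+V(L'),\quad v_i+V(t^{-1}L)
\]
in this link. These paths have common endpoints and length
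$\theta+(\pi-2\theta)+\theta=\pi$. So their union $\Theta$ has
intrinsic diameter at most $\pi$. The link of $y$ in $S_i$ is the part
of $\Theta$ spanned by the vertices of level at least $1$. It is
therefore the intersection of $\Theta$ with the link in $Z$.

Let $\alpha$ be an embedded arc in the link in $Z$ that meets the link
in $S_i$ exactly in its two endpoints. Then $\alpha$ meets $\Theta$
only in its endpoints, and a path in $\Theta$ of length at most $\pi$
closes it up to an embedded cycle. By Lemma~\ref{lem:link}, $\alpha$
has length at least $\pi$ in the metric of that lemma. As we saw in
the proof of Theorem~\ref{thm:npc}, its length in the link in $Z$ is
no smaller.
\end{proof}

Let $\widetilde B$ be the preimage of $B$ in $X$. By
Theorem~\ref{thm:fg} it is a connected graph of bounded degree on
which $\Gamma$ acts freely and cocompactly. So the orbit maps
$\Gamma\to\widetilde B$ are quasi-isometries. By
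Theorem~\ref{thm:convex}, the outer boundary of a lift of $C_i$ is a
copy of $G_i$ in $\widetilde B$.

\begin{thm}\label{thm:qi}
Suppose that $(G_i)$ is an expander. Then the inclusions
$G_i\to\widetilde B$ and $\widetilde B\to X$ are bi-Lipschitz on
vertices, with constants independent of $i$.
\end{thm}

\begin{proof}
The index of $\Lambda(f_i)$ in $\Lambda(p_0)$ is at most
$|\cO/f_i\cO|=q^{4\deg f_i}$, and $\deg f_i\le(m+1)e_i$. Hence
$\diam G_i=O(e_i)$. So there is a constant $\kappa_1\ge5$ such that
the base of the $i$th cap has intrinsic diameter at most
$\kappa_1/\delta_i$ for all $i$.

We claim that a path in a cap with both endpoints in the base can be
replaced by a path in the base that has the same endpoints and is at
most $\kappa_1$ times as long. Let $\sigma$ be the function on the
$i$th cap that is affine on triangles, equal to $0$ at the apex and
equal to $1$ on the base. By \eqref{eq:cap}, each triangle has
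altitude $1/\sin\delta_i$ from the apex, and its two sides at the apex
are at most $2/\sqrt3$ times this altitude. So $\sigma$ is
$\delta_i$-Lipschitz, and central projection from the apex to the base
stretches tangent vectors by at most $(1+2/\sqrt3)/\sigma$. If the
path stays in $\{\sigma\ge1/2\}$, then its projection is at most five
times as long. Otherwise its length is at least $1/\delta_i$, and a
shortest path in the base will do. This proves the claim.

Now take a geodesic in $X$ between vertices $x,y$ of $\widetilde B$.
By the claim, we may push it into the preimage of $Z^\circ$ while
multiplying its length by at most $\kappa_1$. Following radial paths
defines a lift of $\rho$, which retracts this preimage onto
$\widetilde B$. It is simplicial, and hence uniformly Lipschitz on
simplices. So there is a constant $\kappa$ with
\[
d_{\widetilde B}(x,y)\le\kappa\,d_X(x,y)
\le\tfrac43\kappa\,d_{\widetilde B}(x,y).
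\]
The same argument inside $C_i$ gives
$d_{G_i}(x,y)\le\kappa\,d_{C_i}(x,y)$ for vertices $x,y$ of its outer
boundary. With Theorem~\ref{thm:convex} we obtain
\[
d_{G_i}(x,y)\le\kappa\,d_X(x,y)
\le\tfrac43\kappa\,d_{\widetilde B}(x,y)
\le\tfrac43\kappa\,d_{G_i}(x,y).\qedhere
\]
\end{proof}

\begin{rem}\label{rem:explicit}
One can also take $G_i$ to be the largest component of the graph
obtained from $\Lambda(f_i)\bs T$ by deleting its $i$-bad vertices.
Then Theorem~\ref{thm:fg} describes $\Gamma$ by explicit formulas.
These components contain the expander supplied by
Lemma~\ref{lem:prune}, since its graphs are connected and have more
than half of the vertices. By Theorem~\ref{thm:convex} and
Section~\ref{sec:A}, this group too has no coarse embedding into
Hilbert space.
\end{rem}

Taking $(G_i)$ to be an expander, we obtain the Main Theorem from
Theorems~\ref{thm:npc}, \ref{thm:fg} and~\ref{thm:qi}.

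\end{document}
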